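\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{question}{Question}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mon}{\mathfrak{m}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\cC}{\mathcal{C}}

\title{On the arithmetic and algorithmic structure of\\ Ramsey multiplicity constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Ramsey multiplicity constant $c(H)$ is the least possible limiting proportion of monochromatic copies of a graph $H$ in a two-colouring of the edges of a large complete graph.

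We prove that determining $c(H)$ is an undecidable problem: no algorithm can tell whether $c(H)$ equals a given algebraic number. The proof uses joins, as in Grosu's work on Tur\'an densities, and combines them with the theorem $\mathrm{MIP}^*=\mathrm{RE}$.

We also show, without that theorem, that $c(H)$ can be irrational, and in fact algebraic of arbitrarily large degree.
\end{abstract}

\tableofcontents

\section{\normalsize Introduction}

Let $H$ be a graph with at least one edge. Write $c(H,n)$ for the minimum, over all red-blue colourings of the edges of $K_n$, of the proportion of copies of $H$ that are monochromatic. This sequence is non-decreasing. Its limit $c(H)$, which is positive by Ramsey's theorem, is the \textit{Ramsey multiplicity constant} of $H$.

It is convenient to pass to graph limits \cite{LovBook}. By a \textit{colouring} we mean a symmetric measurable function $W:[0,1]^2\to[0,1]$. We regard $W$ as the density of red and $\Wb:=1-W$ as the density of blue. With $t$ denoting homomorphism density,
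\[
c(H)=\min_W \mon_H(W),\qquad\text{where}\quad \mon_H(W):=t(H,W)+t(H,\Wb).
\]
A colouring that attains the minimum is called \textit{optimal}.

The problem of determining $c(H)$ starts with Goodman \cite{Goodman}, who proved that $c(K_3)=1/4$. Erd\H os \cite{Erdos62} conjectured that the random colouring is optimal for every clique, and Burr and Rosta \cite{BurrRosta} extended the conjecture to all graphs. These conjectures were disproved by Thomason \cite{Thomason} and Sidorenko \cite{Sidorenko}, respectively. Even $c(K_4)$ remains unknown (see \cite{EZL,PPSS} for later constructions).

The exact values known to us are of two kinds. First there are the \textit{common} graphs, for which the random colouring is optimal and $c(H)=2^{1-e(H)}$. They contain no $K_4$ \cite{JST}, but can have any chromatic number \cite{KVW}. Second, there are graphs for which one colour should form a Tur\'an graph, a construction that Fox \cite{Fox} used to obtain very small constants.

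\begin{theorem}[Fox--Wigderson, \cite{FoxWig}]
Let $k\ge3$, and take a connected graph of chromatic number $k+1$ that has an edge whose removal makes it $k$-colourable. If $H$ is obtained from it by adding sufficiently many pendant edges, then $c(H)=k^{1-v(H)}$.
\end{theorem}

In both cases the answer is a simple rational number. To our knowledge the following two basic questions have remained open.

\begin{question}\label{q:alg}
Is there a general procedure that determines $c(H)$ exactly?
\end{question}

\begin{question}\label{q:rat}
Is $c(H)$ always rational?
\end{question}

For Tur\'an densities of hypergraphs both answers are known. Irrational densities were found by Baber and Talbot \cite{BT} and by Pikhurko \cite{Pikhurko}. Grosu \cite{Grosu} gave explicit ones in every uniformity $r\ge3$, and Liu and Pikhurko \cite{LP} obtained arbitrarily large algebraic degree. Very recently Li, Liu and Liu \cite{LLL} found transcendental densities and proved undecidability, and Li and Liu \cite{LL} extended the latter result to a single forbidden $3$-graph.

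For graphs, the closest result to Question~\ref{q:alg} is the following (see also \cite{BRW}).

\begin{theorem}[Hatami--Norine, \cite{HN}]
It is undecidable whether a given rational linear combination of homomorphism densities is non-negative on all graphs.
\end{theorem}

These undecidability proofs use either forbidden subhypergraphs or coefficients of both signs. The function $\mon_H$ offers neither. It has two terms, both with coefficient $1$, and they involve the same graph.

Say that a colouring \textit{has $k$ parts} if it is constant almost everywhere on each $V_i\times V_j$, for some partition $V_1,\dots,V_k$ of $[0,1]$. Let $c_k(H)$ be the minimum of $\mon_H$ over such colourings. It is the minimum of an explicit polynomial on a polytope, so by Tarski's theorem it is an algebraic number that can be computed exactly. Our main result is the following.

\begin{theorem}\label{thm:main}
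There is an algorithm that converts a Turing machine into a graph $H$ and an integer $k$ with the following properties.
\begin{enumerate}
\item[(i)] If the machine does not halt, then every optimal colouring for $H$ has $k$ parts. In particular $c(H)=c_k(H)$.
\item[(ii)] If the machine halts, then $c(H)<c_k(H)$.
\end{enumerate}
Moreover, $H$ has no triangle and exactly one cycle of length four.
\end{theorem}

This answers Question~\ref{q:alg}. Below, an algebraic number is specified by a polynomial and an isolating interval.

\begin{corollary}\label{cor:und}
No algorithm decides, given a graph $H$ and a real algebraic number $\beta$, whether $c(H)=\beta$.
\end{corollary}
\begin{proof}
With $\beta=c_k(H)$, such an algorithm would solve the halting problem.
\end{proof}

Grosu \cite{Grosu} observed that a computable bound on the degrees and heights of Tur\'an densities would allow one to determine them. Here that route is closed.

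\begin{corollary}\label{cor:height}
There is no computable function $K$ such that every $c(H)$ is a root of a non-zero integer polynomial of degree and height at most $K(H)$.
\end{corollary}
\begin{proof}
Blowing up a best colouring of $K_n$ gives $0\le c(H)-c(H,n)\le v(H)^2/n$. Hence $c(H)$ can be approximated to any accuracy. We could therefore single it out among the finitely many roots permitted by $K(H)$, contrary to Corollary~\ref{cor:und}.
\end{proof}

\begin{corollary}
If ZFC is consistent, then there are $H$ and $k$ for which the equality $c(H)=c_k(H)$ is true but has no proof in ZFC.
\end{corollary}
\begin{proof}
A false equality of this kind is refuted in ZFC by exhibiting a better colouring with finitely many parts and rational parameters. If all true ones were provable, a search through all proofs would solve the halting problem.
\end{proof}

A special case of the same construction answers Question~\ref{q:rat}.

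\begin{theorem}\label{thm:degree}
There are a constant $\gamma>0$ and arbitrarily large graphs $H$ such that $c(H)$ is algebraic of degree at least $\gamma\, v(H)/\log v(H)$.
\end{theorem}

Our use of joins draws on Grosu's theorem \cite{Grosu} that the Tur\'an densities of finite families form a semigroup. The operation there corresponds to the join of two hypergraphs, and one must design a problem for which the join is extremal. Building on \cite{Pikhurko}, Grosu does this in two steps. A Rigidity Lemma provides a finite gadget whose valid partitions are under control. A Collapsing Lemma then shows that an extremal object close to a join is no better than a join.

Our proof has two similar steps, with a red graph that is nearly a join of $k$ very sparse graphs. The new feature is that the join is slightly incomplete: a few pairs between any two parts are blue. These pairs can be rearranged in either direction. The leading effect of a rearrangement is the trace of a quartic polynomial in non-commuting matrices, and the valid partitions of the gadget determine its coefficients. The sign of such a trace is undecidable by the theorem of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. Their theorem has a gap between its two cases, so we need to control the coefficients only approximately.

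Section 2 fixes notation and Section 3 treats the quartic traces. In Section 4 we construct the gadget. Theorem~\ref{thm:main} is proved in Section 5 and Theorem~\ref{thm:degree} in Section 6. Section 7 describes what remains open.

\section{\normalsize Notation}

A \textit{kernel} is a bounded symmetric measurable function $U$ on $[0,1]^2$. We identify it with its integral operator, and write $U^j(x,y)$ for the kernel of the $j$th power. Pointwise statements are meant almost everywhere. The symbol $\|\cdot\|$ stands for the $L^2$ norm of a function and for the Hilbert--Schmidt norm of a matrix or operator.

Given a partition $V_1,\dots,V_k$ of $[0,1]$, we write $\alpha_i$ for the measure of $V_i$ and $U_{ij}$ for the restriction of $U$ to $V_i\times V_j$. A pair is \textit{inner} if it lies in some $V_i\times V_i$, and \textit{crossing} otherwise. For $\omega\in[k]^4$ set
\[
\tr_\omega(U):=\tr(U_{\omega_1\omega_2}U_{\omega_2\omega_3}U_{\omega_3\omega_4}U_{\omega_4\omega_1}),
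\qquad Q(U):=\tr U^4=\sum_{\omega\in[k]^4}\tr_\omega(U).
\]
We call $U$ \textit{hollow} if all $U_{ii}$ vanish. The same notation applies to a real symmetric matrix divided into $k\times k$ blocks. Since $Q^{1/4}$ is the Schatten $4$-norm, H\"older's inequality gives
\begin{equation}\label{eq:holder}
|\tr_\omega(U)|\le Q(U).
\end{equation}
If $\ell\ge4$ is even and the functions $\phi_j$ are orthonormal, then the spectral theorem and Jensen's inequality give
\begin{equation}\label{eq:cycle}
t(C_\ell,U)=\tr U^\ell\ge\sum_j\|U\phi_j\|^\ell\ge\sum_j\langle\phi_j,U\phi_j\rangle^\ell .
\end{equation}

Let $\cC_k$ be the set of $\omega\in[k]^4$ whose cyclically consecutive entries are distinct. For $p\in[0,1]^k$ put $|p|:=\sum p_i$, and let $\Delta_k:=\{p\in[0,1]^k:|p|=1\}$. The \textit{join} $T_p$ is the colouring with $k$ parts of equal measure that equals $p_i$ on $V_i\times V_i$ and $1$ on crossing pairs. Thus $T:=T_0$ is the Tur\'an colouring.

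By a \textit{partition of a graph} $G$ we mean a map $\sigma:V(G)\to[k]$. An edge is \textit{inner} if its ends have the same image, and \textit{crossing} otherwise. A partition without inner edges is \textit{proper}.

\section{\normalsize The Trace Principle}

\begin{definition}
A \emph{form} is a family $q=(q_\omega)_{\omega\in\cC_k}$ of rational numbers $q_\omega\ge1$. We write $q(U):=\sum q_\omega\tr_\omega(U)$. The form is \emph{positive} if $q(U)\ge Q(U)$ for every hollow matrix $U$. It is \emph{negative} if $q(U)\le-Q(U)$ for some hollow matrix $U\ne0$.
\end{definition}

By approximation with kernels of finite rank, a positive form satisfies $q(U)\ge Q(U)$ for hollow kernels as well.

A \textit{game} consists of two disjoint finite sets $X,Y$ of questions, a finite set of answers, a rational probability distribution on $X\times Y$, and a set of winning quadruples $(x,y,a,b)$. Let $w_{xyab}$ be the probability of $(x,y)$ if the quadruple is winning, and $0$ otherwise. The \textit{entangled value} of the game is the supremum of
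\[
\sum w_{xyab}\,\langle\psi,(E_{xa}\otimes E_{yb})\psi\rangle
\]
over all $d$, all unit vectors $\psi\in\mathbb C^d\otimes\mathbb C^d$, and all positive semidefinite $d\times d$ matrices $E_{za}$ with $\sum_aE_{za}=I$ for each $z\in X\cup Y$.

\begin{theorem}[Ji--Natarajan--Vidick--Wright--Yuen, \cite{MIP}]\label{thm:mip}
There is an algorithm that converts a Turing machine into a game whose entangled value is $1$ if the machine halts, and at most $1/2$ otherwise.
\end{theorem}

\begin{lemma}[The Trace Principle]\label{lem:trace}
There is an algorithm that converts a Turing machine into an integer $k\ge3$ and a form, which is negative if the machine halts and positive otherwise.
\end{lemma}
\begin{proof}
Take the game of Theorem~\ref{thm:mip}. Let $J$ be the set of pairs $(z,a)$ of a question and an answer, ordered arbitrarily. For a family $S=(S_j)_{j\in J}$ of real positive semidefinite matrices of the same size, put
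\[
w(S):=\sum w_{xyab}\tr(S_{xa}S_{yb}),\qquad K_z:=\sum_aS_{za}.
\]
The entangled value is the supremum of $w(S)$ over the families in which all $K_z$ equal one matrix $K$ with $\|K\|=1$. This reformulation is known \cite{SV}, and we recall why it holds. Write $\psi=\sum K_{ii}\,e_i\otimes e_i$ in Schmidt form, with $K$ diagonal. Then
\[
\langle\psi,(E_{xa}\otimes E_{yb})\psi\rangle=\tr(S_{xa}S_{yb}),
\]
where $S_{xa}=K^{1/2}E_{xa}K^{1/2}$ and $S_{yb}=K^{1/2}E_{yb}^{\top}K^{1/2}$. These formulas can be inverted on the range of $K$. Finally, replacing a Hermitian matrix $S'+iS''$ by $2^{-1/2}\left(\begin{smallmatrix}S'&-S''\\S''&S'\end{smallmatrix}\right)$ preserves semidefiniteness and inner products, so real matrices suffice.

Now let $n$ be the number of questions and fix a question $z_0$. For an arbitrary family $S$ put $K:=K_{z_0}$ and
\[
f(S):=\tfrac34\|K\|^2+\tfrac32n\sum_z\|K_z-K\|^2-w(S).
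\]
If the machine halts, then $f(S)\le-1/8$ for some family in which all $K_z$ equal $K$ and $\|K\|=1$. In this family $\|S_j\|\le1$ for every $j$.

If the machine does not halt, then $f(S)\ge0$ for all $S$. To see this, let $K':=K+\sum_z(K_z-K)_+$, where the subscript denotes the positive part. Each $K'-K_z$ is positive semidefinite, and we add it to one of the matrices $S_{za}$. This does not decrease $w$, and it makes all the sums equal to $K'$. Therefore
\[
w(S)\le\tfrac12\|K'\|^2\le\tfrac12\Big(\|K\|+\sum_z\|K_z-K\|\Big)^2\le\tfrac34\|K\|^2+\tfrac32n\sum_z\|K_z-K\|^2 .
\]

It remains to remove the negative coefficients. Index the blocks by $0$, the elements of $J$, and the two-element subsets of $J$; this defines $k$. For a hollow matrix $U$ let $S_j:=U_{0j}U_{j0}$, so that $\tr(S_iS_j)=\tr_{(0,i,0,j)}(U)$. In $f(S)$ this term can have a negative coefficient only if $i\ne j$. For $e=\{i,j\}$ we have
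\begin{equation}\label{eq:square}
\|U_{i0}U_{0j}+U_{ie}U_{ej}\|^2=\tr_{(0,i,0,j)}(U)+2\tr_{(i,0,j,e)}(U)+\tr_{(e,i,e,j)}(U).
\end{equation}
Adding large integer multiples of these squares to $f(S)$, we obtain a combination $q'(U)$ of the $\tr_\omega(U)$, $\omega\in\cC_k$, with non-negative rational coefficients. Define the form $q$ by $q_\omega:=16k^4q'_\omega+1$, so that $q(U)=16k^4q'(U)+Q(U)$.

If the machine does not halt, then $q'\ge0$ and $q$ is positive. If it halts, take the family $S$ found above. Set $U_{0j}:=S_j^{1/2}$, and for $e=\{i<j\}$ set $U_{ie}:=S_i^{1/2}$ and $U_{je}:=-S_j^{1/2}$. Extend symmetrically, with all other blocks zero. The squares \eqref{eq:square} vanish, so $q'(U)\le-1/8$. Each block has Schatten $4$-norm at most $1$, so $Q(U)\le k^4$. Hence $q(U)\le-2k^4+Q(U)\le-Q(U)$.
\end{proof}

\section{\normalsize The construction}

\subsection{\normalsize Breaking the symmetry}

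The set of partitions of a graph is invariant under permutations of $[k]$, while our form is not. We shall tell the parts apart by giving them different inner densities.

\begin{definition}\label{def:weight}
A \emph{weighting of degree $s\ge0$} for a form $q$ is a family $(\Psi_\omega)_{\omega\in\cC_k}$ of homogeneous polynomials of degree $s$ in $y_1,\dots,y_k$ with the following properties.
\begin{enumerate}
\item[(i)] Every monomial of degree $s$ has a positive rational coefficient in every $\Psi_\omega$.
\item[(ii)] The family is unchanged when a permutation of $[k]$ is applied simultaneously to the variables and to the entries of $\omega$.
\item[(iii)] Let $\Phi(y):=(\sum_iy_i^2)\sum_\omega\Psi_\omega(y)$. If $y\in\Delta_k$ satisfies $y_1\le\dots\le y_k$ and $\Phi(y)\le2\min_{\Delta_k}\Phi$, then there is a $\theta>0$ such that $|\theta\Psi_\omega(y)-q_\omega|\le1/(4k^4)$ for all $\omega\in\cC_k$.
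\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:weight}
Every form has a weighting, and one can be computed.
\end{lemma}
\begin{proof}
Fix a rational point $y^*\in\Delta_k$ with $0<y_1^*<\dots<y_k^*$. For an integer $r\geq1$ and a rational $\xi>0$ put
\[
\Gamma_\omega(y):=\xi|y|^{rk(k+1)/2}+\sum_{\pi}q_{\pi^{-1}\omega}\prod_{j=1}^k\big(y_{\pi(j)}/y_j^*\big)^{rj},
\]
where $\pi$ runs over the permutations of $[k]$. This family satisfies (i) and (ii). At $y=y^*$ the identity permutation contributes $q_\omega$. By the rearrangement inequality, the contribution of any other permutation tends to $0$ as $r\to\infty$. So we can fix $r$ and $\xi$ such that $|\Gamma_\omega-q_\omega|\le1/(4k^4)$ in a neighbourhood of $y^*$.

For a large integer $C$, the symmetric homogeneous polynomial
\[
\Lambda(y):=C|y|^{2\cdot k!}+\prod_\pi\sum_{j}\big(y_{\pi(j)}-|y|\,y_j^*\big)^2
\]
has positive coefficients. Its minimum on $\Delta_k$ is attained exactly at the permutations of $y^*$. Let $\Psi_\omega:=\Lambda^n\Gamma_\omega$. The function $\Phi/\Lambda^n$ is positive on $\Delta_k$ and independent of $n$. Hence, for large $n$, every $y$ as in (iii) lies in the chosen neighbourhood of $y^*$, and we may take $\theta=\Lambda(y)^{-n}$. Condition (iii) is decidable by Tarski's theorem, so suitable parameters can be found by search.
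\end{proof}

\subsection{\normalsize The Rigidity Lemma}

Fix a weighting of degree $s$ and put $m:=s+2$. Let $M$ be the disjoint union of $s$ edges and one path with two edges, which we call the \textit{cherry}. Thus $M$ has $m$ edges. Let $F$ be the disjoint union of $M$ and a $4$-cycle $Z$ with labelled vertices. A partition of a graph containing $F$ is \textit{valid} if its inner edges are exactly the edges of $M$.

We need two classical facts. Recall that in the power $K_k^t$ two elements of $[k]^t$ are adjacent if they differ in every coordinate.

\begin{theorem}\label{thm:classical}
Let $k\ge3$.
\begin{enumerate}
\item[(i)] \emph{(Bollob\'as--Sauer, \cite{BS})} There are uniquely $k$-colourable graphs of arbitrarily large girth.
\item[(ii)] \emph{(Greenwell--Lov\'asz, \cite{GL})} Every proper partition $K_k^t\to[k]$ is a coordinate projection followed by a permutation of $[k]$.
\end{enumerate}
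\end{theorem}

The next lemma plays the role of the Rigidity Lemma of \cite{Grosu}. Its part (B) is a weighted variant of a theorem of M\"uller \cite{Muller}.

\begin{lemma}[The Rigidity Lemma]\label{lem:rigid}
One can construct a graph $A$ containing $F$ as an induced subgraph, and a number $a>0$, with the following properties.
\begin{enumerate}
\item[(A)] $\chi(A)\le k+1$, every cycle of $A$ other than $Z$ is longer than $g:=8m+30$, and no vertex outside $F$ has two neighbours in $F$.
\item[(B)] Every valid partition of $F$ extends to a valid partition of $A$. Moreover, for $\omega\in\cC_k$,
\[
\sum_{\sigma}\prod_{uv\in M}y_{\sigma(u)}=a\Big(\sum_iy_i^2\Big)\Psi_\omega(y),
\]
where $\sigma$ runs over the valid partitions of $A$ that restrict to $\omega$ on $Z$.
\item[(C)] Every partition of $A$ that is not valid has at least $m+1$ inner edges outside $Z$.
\item[(D)] The ends of each edge of $Z$ are joined by two edge-disjoint paths that use no edge of $Z$.
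\item[(E)] $A$ has no bridge.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a uniquely $k$-colourable graph of girth greater than $g$. It is connected and has no bridge, since otherwise we could permute the colours on one side of a cut. Choose two distinct vertices of the same colour, and glue $g+1$ copies of the graph into a chain along these vertices. We call the result an \textit{equality link}. If in the last copy we use two vertices of different colours instead, we get an \textit{inequality link}. The ends of a link are at distance greater than $g$. An assignment of values to the ends extends to a proper partition of the link if and only if the values are equal, respectively different. The number of extensions is then independent of the values.

A valid partition of $F$ is given by some $\omega\in\cC_k$, the value $i_0$ on the cherry, and the values $i_1,\dots,i_s$ on the other edges of $M$. Let its weight $\nu$ be the coefficient of $y_{i_1}\cdots y_{i_s}$ in $\Psi_\omega$, divided by the number of sequences $(i_1,\dots,i_s)$ that give this monomial. The weights are positive, rational and invariant under permutations of $[k]$. Make a list $\sigma_1,\dots,\sigma_t$ of the valid partitions of $F$, with multiplicities proportional to $\nu$.

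Start with the disjoint union of $F$ and $K_k^t$, and replace each edge of $K_k^t$ by an inequality link. Connect each $v\in V(F)$ to the vertex $(\sigma_1(v),\dots,\sigma_t(v))$ by an equality link. Finally, add $m+1$ equality links between the ends of each edge of $M$, and two inequality links between the ends of each edge of $Z$. All links are internally disjoint. This is the graph $A$.

By Theorem~\ref{thm:classical}(ii), a partition that is proper on all links acts on $[k]^t$ as the $j$th projection followed by a permutation $\pi$. It therefore restricts to the valid partition $\pi\circ\sigma_j$ on $F$. Conversely, each pair $(\pi,j)$ arises from the same positive number of valid partitions of $A$. By invariance of $\nu$, the number of pairs giving a fixed partition of $F$ is proportional to its weight. This proves (B).

If some edge of $M$ is crossing, then each of the $m+1$ links parallel to it has an inner edge. If all edges of $M$ are inner and the partition is not valid, then by the previous paragraph some link has an inner edge. This proves (C).

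To colour $A$ with $k+1$ colours, take a valid partition and give a new colour to the centre of the cherry and to one end of each other edge of $M$. A cycle other than $Z$ either stays in one copy of the graph we started with or runs through a whole link. The remaining assertions are clear from the construction.
\end{proof}

Adding isolated edges to $A$ preserves (A)--(D), with a different value of $a$.

\section{\normalsize The optimal colourings}

In this section we prove Theorem~\ref{thm:main}. The graph $H$ will consist of $A$ and many long cycles. We first show that the cycles push an optimal colouring towards a join, and then determine its structure.

\subsection{\normalsize Long cycles}

Given a colouring $W$ and a partition $V_1,\dots,V_k$, let $\iota$ be the integral of $W$ over the inner pairs and $\iota'$ the integral of $\Wb$ over the crossing pairs. Set
\[
E:=\iota+\iota'^2+\sum_i(\alpha_i-1/k)^2,\qquad a_j(x):=\frac1{\alpha_j}\int_{V_j}\Wb(x,y)\,dy .
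\]
To \textit{sort} the partition is to move every $x$ to the first part $V_j$ for which $a_j(x)$ is largest. Suppose that $\iota$, $\iota'$ and all $|\alpha_i-1/k|$ are at most a small number $\delta$. A point that moves from $V_i$ to $V_j$ has $a_i(x)\le1/2$ or $a_j(x)\ge1/2$, so only a set of measure $O(\delta)$ moves. After sorting, these quantities are therefore still $O(\delta)$, and with respect to the new partition
\begin{equation}\label{eq:sorted}
a_j(x)\le a_i(x)+O(\delta)\qquad\text{for all $x\in V_i$ and all $j$.}
\end{equation}

\begin{lemma}\label{lem:stab}
Given $k\ge3$, one can compute an even $\ell\ge6$ and $\xi,C>0$ such that the following holds. If $\tau:=t(K_{k+1},W)\le\xi$ and $t(C_\ell,\Wb)\le2k^{1-\ell}$, then some partition satisfies
\[
t(C_\ell,\Wb)\ge k^{1-\ell}(1+E-C\tau).
\]
\end{lemma}
\begin{proof}
Let $\delta$ be small in terms of $k$. By \eqref{eq:cycle}, the edge density of $\Wb$ is at most $(2k)^{1/\ell}/k$. The Erd\H os--Simonovits stability theorem \cite{Simonovits} and the graph removal lemma are effective. For large $\ell$ and small $\xi$ they give a partition into $k$ equal parts with $\iota,\iota'\le\delta$. Sort it.

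Call $x\in V_i$ \textit{wild} if $a_i(x)<1-1/216$. Call it \textit{heavy} if it is not wild and $a_j(x)\ge1/3$ for some $j\ne i$. By \eqref{eq:sorted}, a wild point has red degree $\Omega(1)$ into every part. As $\iota'=O(\delta)$, the density of red copies of $K_{k+1}$ through it is $\Omega(1)$. So the wild points have measure $O(\tau)$.

If $x,y\in V_i$ are neither wild nor heavy, then $\int_{V_j}W(x,z)W(y,z)\,dz\ge\alpha_j/3$ for all $j\ne i$. In the same way, such pairs contribute $O(\tau)$ to $\iota$. Let $h$ be the measure of the set of heavy points, and put
\[
X:=\sum_j\alpha_j\int_{[0,1]\setminus V_j}a_j^2 .
\]
Then $X\ge h\min\alpha_j/9$, and $X\ge\iota'^2$ by the Cauchy--Schwarz inequality. Since $\max\alpha_j\le2\min\alpha_j$, we get
\[
\iota\le O(\tau)+\frac{2h\max\alpha_j}{216}\le O(\tau)+X/6 .
\]
Let $\phi_j:=\alpha_j^{-1/2}1_{V_j}$. Using $a_j^2\ge1-2(1-a_j)$ on $V_j$, we obtain
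\[
\Sigma:=\sum_j\|\Wb\phi_j\|^2=\sum_j\alpha_j\int a_j^2\ge\sum_j\alpha_j^2-2\iota+X\ge\frac1k+\frac E2-O(\tau).
\]
Finally, \eqref{eq:cycle} and convexity give
\[
t(C_\ell,\Wb)\ge k(\Sigma/k)^{\ell/2}\ge k^{1-\ell}\Big(1+\frac{\ell k}{2}\Big(\Sigma-\frac1k\Big)\Big).\qedhere
\]
\end{proof}

\subsection{\normalsize The approximate structure}

For the rest of this section fix a form $q$, a weighting, a graph $A$ with properties (A)--(D), and $\ell$ as in Lemma~\ref{lem:stab}. Let $H$ be the disjoint union of $A$ and $N$ copies of $C_\ell$. Asymptotic notation refers to $N\to\infty$, and $\Omega(\cdot)$ always denotes a non-negative quantity. All implicit constants and rates of convergence are computable from the fixed data. In particular, one can compute how large $N$ has to be.

Define
\[
\kappa:=\left(\frac{t(C_\ell,T)}{t(C_\ell,\Tb)}\right)^N,\qquad \eps:=(N/\kappa)^{1/(m-1)},\qquad\eta:=N\eps=\kappa\eps^m .
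\]
Here $t(C_\ell,\Tb)=k^{1-\ell}<2^{-\ell}<t(C_\ell,T)$, so $\eps$ and $\eta$ are exponentially small. We normalise the two terms of $\mon_H$ by
\[
\mu_R(W):=k^{(\ell-1)N}t(H,W),\qquad\mu_B(W):=k^{(\ell-1)N}t(H,\Wb),\qquad\mu:=\mu_R+\mu_B .
\]
Put $b:=t(A,\Tb)$ and $a':=ak^{-v(A)}$. For $|p|=O(\eps)$, properties (B) and (C) give $t(A,T_p)=a'\Phi(p)+O(\eps^{m+1})$. Also $t(C_\ell,\overline{T_p})=k^{-\ell}\sum(1-p_i)^\ell$. Hence
\begin{equation}\label{eq:test}
\mu(T_p)=b-\frac{b\ell}{k}N|p|+a'\kappa\Phi(p)+o(\eta).
\end{equation}

Let $W$ be an optimal colouring for $H$. After exchanging the colours if necessary, its edge density is at least $1/2$. Taking every $p_i$ in \eqref{eq:test} to be a small constant multiple of $\eps$, and using $m\ge2$, we see that
\begin{equation}\label{eq:upper}
\mu(W)\le b-\Omega(\eta).
\end{equation}

\begin{claim}\label{clm:close}
There is a partition for which $E$ is exponentially small.
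\end{claim}
\begin{proof}
As $t(C_\ell,W)\ge2^{-\ell}$, it follows from \eqref{eq:upper} that $t(A,W)$ is exponentially small. By (A), the graph $A$ is contained in a blow-up of $K_{k+1}$. Jensen's inequality, applied to one vertex of $K_{k+1}$ at a time, gives $t(A,W)\ge\tau^{O(1)}$ for $\tau=t(K_{k+1},W)$. So $\tau$ is exponentially small too.

Next, $t(A,\Wb)\ge c(A)-t(A,W)=\Omega(1)$, so \eqref{eq:upper} gives $t(C_\ell,\Wb)\le k^{1-\ell}(1+O(1/N))$. Thus Lemma~\ref{lem:stab} applies, and its partition has $E=O(1/N)$. Counting only the maps that send each component of $A$ into a single part, and using convexity, we have for every partition
\begin{equation}\label{eq:blueA}
t(A,\Wb)\ge b-O(\iota).
\end{equation}
Consequently $(1-O(E))(1+E-C\tau)^N\le1$. This gives $E-C\tau\le O(E/N)$, so $E=O(\tau)$.
\end{proof}

Sort this partition and keep the result from now on. Then $E$ is still exponentially small, and \eqref{eq:sorted} holds with error $o(1)$. Let $P$ be the colouring obtained by averaging $W$ over each $V_i\times V_j$, with values $P_{ij}$. Put $p_i:=P_{ii}$, and number the parts so that $p_1\le\dots\le p_k$.

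The densities of $C_\ell$ in $W$ and in $P$ are exponentially close to that in $T$, and likewise in blue. Their $N$th powers therefore agree up to a factor $1+o(1)$. In particular,
\[
\mu_R:=\mu_R(W)=(1+o(1))\kappa\,t(A,W),\qquad\mu_B:=\mu_B(W)=b+o(1).
\]
By \eqref{eq:cycle} and convexity, $t(C_\ell,\Wb)\ge\sum\alpha_i^\ell(1-p_i)^\ell\ge k^{1-\ell}(1-\sum\alpha_ip_i)^\ell$. With \eqref{eq:blueA} this gives
\begin{equation}\label{eq:bluelower}
\mu_B\ge b-(1+o(1))\frac{b\ell}{k}N|p| .
\end{equation}
Comparing with \eqref{eq:upper}, we conclude that $|p|=\Omega(\eps)$.

\begin{claim}\label{clm:vertex}
If $x\in V_i$ and $j\ne i$, then $a_j(x)\le3/4$.
\end{claim}
\begin{proof}
Replacing the measure $dx$ by $(1+\zeta f(x))dx$, where $f$ is bounded with mean zero and $|\zeta|$ is small, cannot decrease $\mon_H$. Differentiate at $\zeta=0$. It follows that the sum over $v\in V(H)$ of the densities of monochromatic copies of $H$ with $v$ placed at $x$ is independent of $x$. So this sum equals $v(H)\mon_H(W)$. Keeping only blue copies and the $N\ell$ vertices on the cycles, we get
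\[
N\ell\,\mu_B\,\frac{\Wb^{\,\ell}(x,x)}{t(C_\ell,\Wb)}\le(N\ell+v(A))\,b .
\]
In the integral for $\Wb^{\,\ell}(x,x)$, replace each factor not involving $x$ by the indicator of the inner pairs. This shows that $\Wb^{\,\ell}(x,x)=k^{1-\ell}\sum_ja_j(x)^2+o(1)$. Hence $\sum_ja_j(x)^2\le1+o(1)$, and \eqref{eq:sorted} gives $a_j(x)\le2^{-1/2}+o(1)$ for $j\neq i$.\end{proof}

We also need the first-order condition for pairs. Let $\partial A(W)(x,y)$ be half the sum, over the ordered edges $uv$ of $A$, of the density of $A-uv$ in $W$ with $u,v$ placed at $x,y$. The gradients of $\mu_R$ and $-\mu_B$ at $W$ are
\[
R=(1+o(1))\kappa\,\partial A(W)+\frac{N\ell\mu_R\,W^{\ell-1}}{t(C_\ell,W)},\qquad
B=(1+o(1))\partial A(\Wb)+\frac{N\ell\mu_B\,\Wb^{\,\ell-1}}{t(C_\ell,\Wb)} .
\]
Note that $B=O(N)$. Since $W$ is optimal,
\begin{equation}\label{eq:kkt}
R\le B\ \text{ wherever }W>0,\qquad B\le R\ \text{ wherever }W<1 .
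\end{equation}

\begin{claim}\label{clm:degree}
Let $x\in V_i$ and $j\ne i$. Then $d(x):=\int_{V_i}W(x,y)\,dy=O(\eps)$ and $a_j(x)=O(\eta)$. Moreover, $R=O(N\eta)$ on crossing pairs.
\end{claim}
\begin{proof}
We first show that for $y\in V_i$,
\begin{equation}\label{eq:rooted}
\partial A(W)(x,y)=\Omega(d(x)\,\iota^{m-2}).
\end{equation}
Place the centre of the cherry at $x$, one leaf at $y$, and the other leaf in $V_i$. Place the other edges of $M$ on inner pairs, and $Z$ in $V_1\times V_2\times V_1\times V_2$. Leaving out the edge $xy$, these placements have total weight $\Omega(d(x)\iota^{m-2})$. Each defines a valid partition of $F$, which extends to a valid partition of $A$ by (B). Place the remaining vertices accordingly. Each of them has at most one neighbour in $F$, and that neighbour lies in a different part. By Claim~\ref{clm:vertex}, the product over the edges leaving $F$ has integral $\Omega(1)$. The edges disjoint from $F$ are crossing, and including them lowers this integral by $O(\iota')=o(1)$. This proves \eqref{eq:rooted}.

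We know that $\iota=\Omega(\eps)$. If $d(x)>0$, then \eqref{eq:kkt} and \eqref{eq:rooted} give $\kappa\,d(x)\eps^{m-2}=O(N)$, that is, $d(x)=O(\eps)$.

Every partition of $A$ has at least $m$ inner edges outside $Z$, and by (A) any $m$ of these form a forest. Integrating over this forest one leaf at a time, we get $t(A,W)=O(\eps^m)$ and $\mu_R=O(\eta)$. If the ends of an edge are placed on a crossing pair, then no component of the forest contains both of them. So the same argument gives $\partial A(W)=O(\eps^m)$ on crossing pairs. Hence $R=O(N\eta)$ there.

Finally, let $y\in V_j$. The bound on $d$ shows that $\Wb^{\,\ell-2}=\Omega(1)$ on $V_j\times V_j$. Therefore $\Wb^{\,\ell-1}(x,y)=\Omega(a_j(x))$ and $B(x,y)=\Omega(Na_j(x))$. If $a_j(x)>0$, then \eqref{eq:kkt} gives $a_j(x)=O(\eta)$.
\end{proof}

In particular, $|p|=\Theta(\eps)$, and $1-P_{ij}=O(\eta)$ for $i\ne j$.

\begin{claim}\label{clm:phi}
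We have $\mu_R=\Theta(\eta)$ and $\Phi(p/|p|)\le2\min_{\Delta_k}\Phi$.
\end{claim}
\begin{proof}
Consider the contribution of a valid partition to $t(A,W)$. The edges of $M$ together with any one further edge form a forest. So, by Claim~\ref{clm:degree}, replacing $W$ by $1$ on all crossing edges changes the contribution by $O(\eps^m\eta)$. For the cherry we use $\int_{V_i}d^2\ge\alpha_i^3p_i^2$. By (B) we obtain $t(A,W)\ge a'\Phi(p)-o(\eps^m)$, and so $\mu_R=\Theta(\eta)$.

Together with \eqref{eq:bluelower} and \eqref{eq:test}, this gives $\mu(W)\ge\mu(T_p)-o(\eta)$. On the other hand, $\mu(W)\le\mu(T_{p'})$ for every $p'$. Taking $|p'|=|p|$ in \eqref{eq:test}, we get $\Phi(p)\le\Phi(p')+o(\eps^m)$, as required.
\end{proof}

\subsection{\normalsize The quartic term}

We now expand $t(A,\cdot)$ around $P$. Expansions of this kind around a constant kernel are a standard tool in the study of common graphs; see \cite{Lovasz11,KVW}. For a kernel $U$, a partition $\sigma$ of $A$ and a set $S\subseteq E(A)$, let $t_\sigma(S)$ be the integral of $\prod_{uv\in S}U(x_u,x_v)$ over $x_v\in V_{\sigma(v)}$, $v\in V(S)$. Then
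\begin{equation}\label{eq:expand}
t(A,P+U)=\sum_S\sum_\sigma t_\sigma(S)\prod_{v\notin V(S)}\alpha_{\sigma(v)}\prod_{uv\in E(A)\setminus S}P_{\sigma(u)\sigma(v)} .
\end{equation}
The blue density $t(A,\Pb-U)$ has the same expansion, with $\Pb$ in place of $P$ and with the sign $(-1)^{|S|}$.

The terms with $S=Z$ add up to $\sum r_\omega\tr_\omega(U)$ in red and to $\sum b_\omega\tr_\omega(U)$ in blue. Here $\omega$ runs over $[k]^4$, and the numbers $r_\omega,b_\omega\ge0$ do not depend on $U$. Put
\[
\kappa':=\left(\frac{t(C_\ell,P)}{t(C_\ell,\Pb)}\right)^N=(1+o(1))\kappa,\qquad\gamma_\omega:=\kappa'r_\omega+b_\omega .
\]

\begin{claim}\label{clm:quartic}
There is a $\lambda=\Theta(\eta)$ such that every hollow kernel $U$ satisfies
\[
\Big|\sum_{\omega\in\cC_k}\gamma_\omega\tr_\omega(U)-\lambda q(U)\Big|\le\frac\lambda2Q(U).
\]
Furthermore, $\gamma_\omega=\Omega(1)$ if $\omega$ is constant, and $\gamma_\omega=o(\eta)$ for all other $\omega\notin\cC_k$.
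\end{claim}
\begin{proof}
By (C), the partitions that are not valid contribute $O(\eps^{m+1})$ to $r_\omega$. Hence $\kappa'r_\omega=o(\eta)$ for $\omega\notin\cC_k$. For $\omega\in\cC_k$, property (B) gives
\[
\kappa'r_\omega=\lambda'\,\Psi_\omega(p/|p|)+o(\eta),\qquad\text{where}\quad\lambda':=\kappa a'k^4|p|^s\sum_ip_i^2=\Theta(\eta).
\]
If $\omega$ is constant, then the constant partition of $A$ shows that $b_\omega=\Omega(1)$. Otherwise, by (D), each partition extending $\omega$ has two crossing edges outside $Z$, so $b_\omega=O(\eta^2)$.

By Claim~\ref{clm:phi} we may apply Definition~\ref{def:weight}(iii) to $p/|p|$. The resulting $\theta$ is $\Theta(1)$, because $q_\omega\ge1$ and $\Psi_\omega$ is positive on $\Delta_k$. With $\lambda:=\lambda'/\theta$ we have $|\gamma_\omega-\lambda q_\omega|\le\lambda/(2k^4)$ for all $\omega\in\cC_k$. Now use \eqref{eq:holder}.
\end{proof}

\subsection{\normalsize The Collapsing Lemma}

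\begin{lemma}[The Collapsing Lemma]\label{lem:collapse}
If $q$ is positive and $N$ is large, then $W=P$.
\end{lemma}
\begin{proof}
Let $U:=W-P$. It has mean zero on each block, and $|U|\le1$. By Claim~\ref{clm:degree}, for $x\in V_i$ the integral $\int_{V_j}|U(x,y)|\,dy$ is $O(\eps)$ if $j=i$, and $O(\eta)$ in every case. We measure $U$ by
\[
Q:=Q(U),\qquad D:=\sum_{i,j}\|U_{ij}1\|^2,\qquad D_0:=\sum_i\|U_{ii}1\|^2 .
\]

\begin{claim}\label{clm:terms}
Let $s_{ij}=s_{ji}>0$ and $\delta\ge0$. Suppose that $\int_{V_j}|U(x,y)|\,dy=O(s_{ij})$ for $x\in V_i$, and that $\|U_{ij}1\|\le\delta s_{ij}$. Given $\sigma$, write $s_e:=s_{\sigma(u)\sigma(v)}$ for $e=uv$. Then the following hold.
\begin{enumerate}
\item[(i)] If $S$ is a non-empty forest, then $t_\sigma(S)=O(\delta^2\prod_{e\in S}s_e)$. If some component of $S$ is a single edge, then $t_\sigma(S)=0$.
\item[(ii)] If $S\ne Z$ and $Z$ is the only cycle in $S$, then $t_\sigma(S)=O(\eta^{3/2}\delta\sqrt Q\prod_{e\in S\setminus Z}s_e)$.
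\item[(iii)] If $S$ contains a cycle other than $Z$, then $t_\sigma(S)=O(\eta^{m+1}Q)$.
\end{enumerate}
\end{claim}
\begin{proof}
The operator $U_{ij}$ has norm $O(s_{ij})$ on $L^\infty$, and also on $L^2$ by the Schur test. Integrate over all vertices of a rooted tree except the root. The result is a function of the root whose $L^\infty$ norm is $O(\prod s_e)$, the product being over the edges of the tree. If the tree has an edge, then its $L^2$ norm is $O(\delta\prod s_e)$, as one sees by following the path from a leaf to the root.

In (i), a component consisting of one edge gives the factor $0$. Otherwise, take a path between two leaves of one component, and integrate over all vertices off this path. Bound the two end edges of the path by $\|U_{ij}1\|\le\delta s_{ij}$, and the other edges of the path by their operator norms.

In (ii), integrating over the vertices outside $Z$ leaves $\tr(h_1Uh_2Uh_3Uh_4U)$, where the $h_i$ are multiplication operators. We absorb any other components of $S$ into $h_1$. Since $S\neq Z$, one of the four functions, say $h_1$, obeys the $L^2$ bound above. The other three obey the $L^\infty$ bound. We have $\|h_1U\|=O(\eta^{1/2}\|h_1\|)$, because $\int U(x,y)^2dy=O(\eta)$. Now apply H\"older's inequality, using the Schatten $4$-norm $Q^{1/4}$ for two of the remaining factors $U$ and the operator norm $O(\eta)$ for the last.

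In (iii), the cycle is longer than $8m+30$, so it has consecutive vertices $v_1,\dots,v_{2m+6}$ outside $Z$. By (A) they induce a path. For $v\in\{v_1,v_3\}$ let
\[
f_v:=\int_{V_{\sigma(v)}}\prod_{u:\,uv\in S}U(z,x_u)\,dz .
\]
Then $\|f_v\|^2$ is the integral over $z,z'$ of a product of at least two factors of the form $(U_{ij}U_{ji})(z,z')$, each bounded by $1$ in absolute value. Keeping two of them and using the Cauchy--Schwarz inequality and \eqref{eq:holder}, we get $\|f_v\|^2\le Q$. The $m+1$ disjoint edges $v_5v_6,\dots,v_{2m+5}v_{2m+6}$ involve no variable of $f_{v_1}$ or $f_{v_3}$. Bounding all other edges by $1$, we obtain
\[
|t_\sigma(S)|\le\|f_{v_1}\|\,\|f_{v_3}\|\Big(\iint|U|\Big)^{m+1}=O(\eta^{m+1}Q).\qedhere
\]
\end{proof}

For the blue expansion use Claim~\ref{clm:terms} with all $s_{ij}=1$ and $\delta^2=D$. Since $\eta^{3/2}\sqrt{DQ}\le D+\eta^3Q$, this gives
\begin{equation}\label{eq:blue}
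t(A,\Wb)\ge t(A,\Pb)+\sum_\omega b_\omega\tr_\omega(U)-O(D)-o(\eta)Q .
\end{equation}

For the red expansion take $s_{ii}=\eps$, take $s_{ij}=\eps^{1/4}$ for $i\ne j$, and let $\delta^2=\eps^{-2}D_0+\eps^{-1/2}D$. In cases (i) and (ii), every inner edge outside $Z$ contributes a factor $O(\eps)$ to the corresponding term of \eqref{eq:expand}, whether or not it lies in $S$. There are at least $m$ such edges. Thus the terms in case (ii) are $o(\eps^m)(\delta^2+Q)$. So are the terms in case (iii), as $\eta^{m+1}=o(\eps^m)$.

A term in case (i) is $O(\eps^{m+1/4}\delta^2)$ unless $\sigma$ is valid and $S\subseteq M$. If $S\subseteq M$, the term vanishes unless $S$ is the cherry. Then $t_\sigma(S)=\|U_{ii}1\|^2$, where $i$ is the part containing the cherry. By (B), for each $i$ there is a valid partition with the cherry in part $i$ and the rest of $M$ in part $k$. As $p_k=\Omega(\eps)$, these non-negative terms add up to $\Omega(\eps^{m-2}D_0)$. This absorbs the part of the errors that involves $D_0$. Multiplying by $\kappa'$ and using $\eta\eps^{-1/2}=o(1)$, we get
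\begin{equation}\label{eq:red}
\kappa't(A,W)\ge\kappa't(A,P)+\sum_\omega\kappa'r_\omega\tr_\omega(U)-O(D)-o(\eta)Q .
\end{equation}

Write $U=U'+U''$, where $U'$ is hollow and $U''$ vanishes on crossing pairs. The triangle inequality gives $Q\le8Q(U')+8Q(U'')$. Since $q$ is positive, Claim~\ref{clm:quartic} and \eqref{eq:holder} imply
\begin{equation}\label{eq:gain}
\sum_\omega\gamma_\omega\tr_\omega(U)\ge\frac\lambda2Q(U')+\Omega(Q(U''))-o(\eta)Q=\Omega(\eta Q).
\end{equation}

It remains to consider the cycles. Let $\psi_1,\dots,\psi_k$ be an orthonormal eigenbasis for $\Pb$ in the space of functions that are constant on the parts. The eigenvalues $\lambda_i$ are $1/k+o(1)$. Each $U\psi_i$ is orthogonal to this space, so $\|\Wb\psi_i\|^2=\lambda_i^2+\|U\psi_i\|^2$. Also $\sum\|U\psi_i\|^2\ge D$. By \eqref{eq:cycle},
\[
t(C_\ell,\Wb)\ge t(C_\ell,\Pb)+\Omega(D).
\]
The same argument with an eigenbasis for $P$ gives $t(C_\ell,W)\ge t(C_\ell,P)$. Combining these two bounds with \eqref{eq:blue}, \eqref{eq:red} and \eqref{eq:gain}, we arrive at
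\begin{align*}
0\ge\frac{\mon_H(W)-\mon_H(P)}{t(C_\ell,\Pb)^N}
&\ge\kappa'\big(t(A,W)-t(A,P)\big)+t(A,\Wb)-t(A,\Pb)+\Omega(ND)\\
&\ge\Omega(\eta Q+ND)-O(D)-o(\eta)Q .
\end{align*}
For large $N$ this forces $Q=0$, and hence $U=0$.
\end{proof}

\subsection{\normalsize End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a Turing machine, apply Lemmas~\ref{lem:trace}, \ref{lem:weight}, \ref{lem:rigid} and \ref{lem:stab} in turn. Then choose $N$ large enough for all the estimates in this section. The required bound does not depend on knowing whether $q$ is positive or negative, so $H$ is computable. Its only cycle of length less than six is $Z$. If the machine does not halt, then $q$ is positive, and (i) follows from the Collapsing Lemma.

Suppose that the machine halts, and assume for a contradiction that some optimal colouring $W$ has $k$ parts. Our partition was obtained by sorting, so points with the same row $W(x,\cdot)$ lie in the same $V_i$. All $V_i$ have positive measure, so they are the parts of $W$. That is, $W=P$.

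We claim that $0<P_{ij}<1$ for $i\ne j$. We already know that $P_{ij}=1-O(\eta)$. Suppose that $P_{ij}=1$, and consider $R$ and $B$ on $V_i\times V_j$. A blue walk from $V_i$ to $V_j$ must visit a third part, so $\Wb^{\,\ell-1}=O(\eta^2)$ there. By (E), a partition of $A$ with one crossing edge has a second one, so $\partial A(\Wb)=O(\eta)$. Hence $B=O(\eta+N\eta^2)=O(\eta)$. On the other hand, $W^{\ell-1}=\Omega(1)$, so Claim~\ref{clm:phi} gives $R=\Omega(N\eta)$. This contradicts \eqref{eq:kkt}.

Since $q$ is negative, there is a hollow matrix $U\ne0$ with $q(U)\le-Q(U)$. Identify the basis vectors of its $i$th block with bounded orthonormal functions of mean zero on $V_i$. This turns $U$ into a hollow kernel with the same traces and with $U_{ij}1=0$ for all $i,j$.

Now keep $N$ fixed and let $\zeta\to0$. By the previous claim, $P+\zeta U$ is a colouring for small $\zeta$. As $PU=\Pb U=0$, the densities of $C_\ell$ in both colours change only by $\zeta^\ell\tr U^\ell$. In \eqref{eq:expand}, every $S$ with a vertex of degree one contributes zero. Every other non-empty $S$ except $Z$ has at least five edges. By Claim~\ref{clm:quartic},
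\[
\frac{\mon_H(P+\zeta U)-\mon_H(P)}{t(C_\ell,\Pb)^N}=\zeta^4\sum_{\omega\in\cC_k}\gamma_\omega\tr_\omega(U)+O(\zeta^5)\le-\frac\lambda2Q(U)\zeta^4+O(\zeta^5).
\]
This is negative for small $\zeta>0$, contradicting the optimality of $W$.
\end{proof}

Let us point out where the gap in Theorem~\ref{thm:mip} was needed. The coefficients $\gamma_\omega$ contain contributions from every partition of $A$, and we know them only approximately. Claim~\ref{clm:quartic} bounds the resulting error by a fraction of $Q(U)$, whatever the rank of $U$. The size of the matrix $U$ enters only through the choice of $\zeta$, which the algorithm never has to make.

\section{\normalsize Irrational constants}

We now prove Theorem~\ref{thm:degree}. Take $k=4$ and $q_\omega=1$ for all $\omega\in\cC_k$. This form is positive, and $\Psi_\omega=1$ is a weighting of degree $0$ for it. Thus $m=2$ and $\kappa=N/\eps$. To the graph given by the Rigidity Lemma add one or two isolated edges, so that the number $e$ of edges becomes even. Call the result $A$, let $h$ be its number of components, and define $H$ as in Section 5.

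\begin{lemma}\label{lem:join}
For large $N$, the join $T_{(z_0,z_0,z_0,z_0)}$ is optimal for some $z_0=\Theta(\eps)$.
\end{lemma}
\begin{proof}
By the Collapsing Lemma, the optimal colouring $W$ of Section 5 equals $P$. The isolated edge gives $B=\Omega(1)$ everywhere, while $R=o(1)$ on crossing pairs by Claim~\ref{clm:degree}. So $P_{ij}=1$ for $i\ne j$, by \eqref{eq:kkt}.

Regard $\mu$ as a function of $(\alpha,p)$, with all crossing pairs red. For suitable constants $C,\xi>0$, the parameters of $P$ lie in the region
\[
\sum\alpha_i=1,\qquad|\alpha_i-1/4|\le2^{-\xi N},\qquad0\le p_i\le C\eps .
\]
The region is convex, and both it and $\mu$ are invariant under permutations of the parts. It is therefore enough to show that $\mu$ is strictly convex there.

By (B) and (C), the red density of $A$ is $\sum h_i(\alpha)p_i^2$ plus terms of degree at least three in $p$, where $h_i=\Omega(1)$. So the Hessian of $\mu_R$ in $p$ has smallest eigenvalue $\Omega(\kappa)$. The mixed second derivatives of $\mu_R$ are $O(N\kappa\eps)=O(N^2)$, and its second derivatives in $\alpha$ are $O(N^2\kappa\eps^2)=o(1)$.

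The function $\mu_B$ is the product of a fixed polynomial, equal to $b+o(1)$ in the region, and the $N$th power of $4^{\ell-1}\sum\alpha_i^\ell(1-p_i)^\ell$. All its second derivatives are $O(N^2)$. Along a unit direction in $\alpha$ with coordinate sum zero, the last expression has an exponentially small first derivative and second derivative $\Omega(1)$. So $\mu_B$ has second derivative $\Omega(N)$ in such a direction.

The Hessian of $\mu$ thus has diagonal blocks with smallest eigenvalues $\Omega(N)$ and $\Omega(\kappa)$, and an off-diagonal block of size $O(N^2)$. It is positive definite because $\kappa$ is exponentially large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $f(z):=\sum_\sigma z^{i(\sigma)}$, where $\sigma$ runs over all partitions of $A$ and $i(\sigma)$ is the number of inner edges. This polynomial has degree $e$ and leading coefficient $4^h$. Put
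\[
u(z):=\frac{(3+z)^\ell+3(1-z)^\ell}{4},\qquad n:=e+\ell N,\qquad Y(z):=4^h(1-z)^n .
\]
Since $\ell$ is even, $u$ is monic with integer coefficients. A direct calculation gives
\[
4^{v(A)}\mu(T_{(z,z,z,z)})=G(z):=f(z)u(z)^N+Y(z).
\]
By Lemma~\ref{lem:join}, $G'(z_0)=0$, and $c(H)$ is a non-zero rational multiple of $\beta:=G(z_0)\in(0,4^h]$. We show that $z_0$ has large degree over $\mathbb Q$, but bounded degree over $\mathbb Q(\beta)$.

As $n$ is even, each of the two summands of $G$ is $4^h$ times a monic polynomial of degree $n$ with bounded roots. If $|z|\ge Cn$ for a large constant $C$, then each summand equals $4^hz^n(1+w)$ for some $|w|<1$, and so $G(z)\ne0$. By the Gauss--Lucas theorem, all roots of $G'$ have modulus $O(N)$.

The leading coefficient of $G'$ is $2\cdot4^hn$. So the minimal polynomial of $z_0$ over $\mathbb Z$ has leading coefficient $O(N)$, and its constant term is a non-zero integer. If $d$ is its degree, then $1\le z_0\cdot(O(N))^d$. Since $z_0$ is exponentially small,
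\begin{equation}\label{eq:deg}
[\mathbb Q(z_0):\mathbb Q]=\Omega(N/\log N).
\end{equation}

Every conjugate of $z_0$ over $\mathbb Q(\beta)$ is a common root of $G-\beta$ and $G'$. To count these roots, fix $\rho\in(1,3/2)$ such that $f$ has no root on the circle $|1-z|=\rho$. On the closed disc bounded by this circle,
\[
|u(z)|\ge\frac{(4-\rho)^\ell-3\rho^\ell}{4}>2\rho^\ell .
\]
Thus $|fu^N|>|Y-\beta|$ on the circle when $N$ is large. By Rouch\'e's theorem, $G-\beta$ has at most $e$ roots in the disc.

For the roots outside the disc, let $R_1:=(1-z)(f'u+Nfu')$ and $R_2:=nfu$. Then $(1-z)fu\,G'=fu^NR_1-YR_2$. So every common root of $G-\beta$ and $G'$ is a root of
\[
L:=Y(R_1+R_2)-\beta R_1,
\]
a polynomial of degree at most $n+e+\ell$. Since $(1-z)u'+\ell u=\ell(3+z)^{\ell-1}$, we have
\[
R_1+R_2=N\ell\,(3+z)^{\ell-1}f+\big((1-z)f'+ef\big)u .
\]
On the circle this has modulus $\Omega(N)$, while $|Y|\ge\rho^n$ and $|\beta R_1|=O(N)$. By Rouch\'e's theorem, $L$ is non-zero and has at least $n$ roots in the disc, counted with multiplicity. It therefore has at most $e+\ell$ roots outside.

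Consequently $[\mathbb Q(z_0):\mathbb Q(\beta)]\le2e+\ell$. Together with \eqref{eq:deg} and $v(H)=\Theta(N)$, this proves the theorem.
\end{proof}

\section{\normalsize Open problems}

We end with three questions that our method does not answer.

\subsection{\normalsize Transcendental constants}

By Corollary~\ref{cor:height}, either some $c(H)$ is transcendental, or the degrees and heights of these constants have no common computable bound. We do not know the optimal colourings in case (ii) of Theorem~\ref{thm:main}.

\begin{problem}
Is there a graph $H$ for which $c(H)$ is transcendental?
\end{problem}

\subsection{\normalsize Common graphs}

The threshold $c_k(H)$ in Corollary~\ref{cor:und} is algebraic, and we have no way of making it rational. In particular, our result says nothing about the threshold $2^{1-e(H)}$.

\begin{problem}
Is it decidable whether $c(H)$ equals a given rational number? Is it decidable whether a graph is common?
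\end{problem}

\subsection{\normalsize Connected graphs}

Our graphs are disconnected, and we used throughout that $t(H,\cdot)$ is a product over the components. A natural connected substitute is obtained by attaching all the cycles to one vertex of $A$.

\begin{problem}
Do Theorems~\ref{thm:main} and~\ref{thm:degree} hold for connected graphs?
\end{problem}

\begin{thebibliography}{99}
\small

\bibitem{BT} R. Baber and J. Talbot. New Tur\'an densities for 3-graphs. \textit{Electron. J. Combin.} 19(2), 2012.

\bibitem{BRW} G. Blekherman, A. Raymond and F. Wei. Undecidability of polynomial inequalities in weighted graph homomorphism densities. \textit{Forum Math. Sigma} 12:e40, 2024.

\bibitem{BS} B. Bollob\'as and N. Sauer. Uniquely colourable graphs with large girth. \textit{Canad. J. Math.} 28:1340--1344, 1976.

\bibitem{BurrRosta} S. A. Burr and V. Rosta. On the Ramsey multiplicities of graphs---problems and recent results. \textit{J. Graph Theory} 4:347--361, 1980.

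\bibitem{Erdos62} P. Erd\H os. On the number of complete subgraphs contained in certain graphs. \textit{Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl.} 7:459--464, 1962.

\bibitem{EZL} C. Even-Zohar and N. Linial. A note on the inducibility of 4-vertex graphs. arXiv:1312.1205.

\bibitem{Fox} J. Fox. There exist graphs with super-exponential Ramsey multiplicity constant. \textit{J. Graph Theory} 57:89--98, 2008.

\bibitem{FoxWig} J. Fox and Y. Wigderson. Ramsey multiplicity and the Tur\'an coloring. \textit{Adv. Comb.}, 2023.

\bibitem{Goodman} A. W. Goodman. On sets of acquaintances and strangers at any party. \textit{Amer. Math. Monthly} 66:778--783, 1959.

\bibitem{GL} D. Greenwell and L. Lov\'asz. Applications of product colouring. \textit{Acta Math. Acad. Sci. Hungar.} 25:335--340, 1974.

\bibitem{Grosu} C. Grosu. On the algebraic and topological structure of the set of Tur\'an densities. \textit{J. Combin. Theory Ser. B} 118:137--185, 2016.

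\bibitem{HN} H. Hatami and S. Norine. Undecidability of linear inequalities in graph homomorphism densities. \textit{J. Amer. Math. Soc.} 24:547--565, 2011.

\bibitem{JST} C. Jagger, P. \v S\v tov\'\i\v cek and A. Thomason. Multiplicities of subgraphs. \textit{Combinatorica} 16:123--141, 1996.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. \textit{Commun. ACM} 64(11):131--138, 2021. Full version: arXiv:2001.04383.

\bibitem{KVW} D. Kr\'al', J. Volec and F. Wei. Common graphs with arbitrary chromatic number. arXiv:2206.05800.

\bibitem{LLL} Li, Liu and Liu. Transcendence and undecidability in hypergraph Tur\'an densities. Preprint, 2026; as reported in \cite{LL}.

\bibitem{LL} H. Li and X. Liu. Turing universality, computability, and incompleteness in hypergraph Tur\'an theory. arXiv:2609.04295.

\bibitem{LP} X. Liu and O. Pikhurko. Hypergraph Tur\'an densities can have arbitrarily large algebraic degree. \textit{J. Combin. Theory Ser. B} 161:407--416, 2023.

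\bibitem{Lovasz11} L. Lov\'asz. Subgraph densities in signed graphons and the local Simonovits--Sidorenko conjecture. \textit{Electron. J. Combin.} 18:P127, 2011.

\bibitem{LovBook} L. Lov\'asz. \textit{Large Networks and Graph Limits}. American Mathematical Society, 2012.

\bibitem{Muller} V. M\"uller. On colorings of graphs without short cycles. \textit{Discrete Math.} 26:165--176, 1979.

\bibitem{PPSS} O. Parczyk, S. Pokutta, C. Spiegel and T. Szab\'o. New Ramsey multiplicity bounds and search heuristics. arXiv:2206.04036.

\bibitem{Pikhurko} O. Pikhurko. On possible Tur\'an densities. \textit{Israel J. Math.} 201:415--454, 2014.

\bibitem{Sidorenko} A. F. Sidorenko. Cycles in graphs and functional inequalities. \textit{Math. Notes} 46:877--882, 1989.

\bibitem{SV} J. Sikora and A. Varvitsiotis. Linear conic formulations for two-party correlations and values of nonlocal games. \textit{Math. Program.} 162:431--463, 2017.

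\bibitem{Simonovits} M. Simonovits. A method for solving extremal problems in graph theory, stability problems. In \textit{Theory of Graphs (Tihany, 1966)}, pages 279--319. Academic Press, 1968.

\bibitem{Thomason} A. Thomason. A disproof of a conjecture of Erd\H os in Ramsey theory. \textit{J. London Math. Soc.} (2) 39:246--255, 1989.

\end{thebibliography}

\end{document}
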